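\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{L\'evy's area formula for fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 60G22; Secondary 60L20, 60E10, 47B35}
\keywords{fractional Brownian motion, L\'evy area, Wiener--Hopf factorization, density bounds}

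\begin{abstract}
We determine the joint law of the endpoint and the L\'evy area of a planar fractional Brownian motion, for every Hurst parameter $H\in(1/4,1)$. L\'evy's classical formula remains true once its hyperbolic functions are replaced by two entire functions built from a single phase. This phase is given by an explicit series which converges geometrically, uniformly in its argument. We deduce three-term asymptotics for the eigenvalues of the area, the exact decay of its characteristic function and the Gevrey order of its density. Finally, we prove matching global upper and lower bounds for the joint density.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $B=(B^{(1)},B^{(2)})$ be a planar fractional Brownian motion (fBm) with Hurst parameter $H\in(1/4,1)$. Its components are thus independent centered Gaussian processes starting at $0$, with $\EX|B^{(j)}_t-B^{(j)}_s|^2=|t-s|^{2H}$. We consider the iterated integral and the L\'evy area
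$$
X=\int_0^1B^{(1)}_t\,dB^{(2)}_t,\qquad A=X-\frac12B_1^{(1)}B_1^{(2)}.
$$
Both are $L^2$-limits of their Riemann sums on equidistant grids \cite{CQ,NTU}, and other time horizons are obtained by scaling. After the increments, these are the first quantities which enter the solution of a differential equation driven by $B$, and the Milstein scheme needs them as input. The range of $H$ is the natural one: for $H\le1/4$ there is no square integrable area depending locally on $B$, see \cite{CF}.

\smallskip

For $H=1/2$, L\'evy \cite{Le} found that
\begin{equation}\label{levy}
\EX\big[e^{i\lambda A}\,\big|\,B_1=x\big]=\frac{\lambda}{2\sinh(\lambda/2)}\exp\Big(-\frac{|x|^2}{2}\Big(\frac\lambda2\coth\frac\lambda2-1\Big)\Big).
\end{equation}
The simulation of Brownian iterated integrals \cite{GL,Wi} and the analysis of the heat kernel on the Heisenberg group \cite{BGG,Ga,Li} both rest on this identity. In the fractional case, Neuenkirch, Tindel and Unterberger \cite{NTU} point out that the distribution of $X$ is not known, and this is their reason for discretizing it. What has been obtained so far is of three kinds. \textit{(i)} The variance is explicit \cite{BC}, the errors of the standard discretizations are understood \cite{NTU}, and schemes which avoid the area have been analyzed \cite{DNT,FR}. \textit{(ii)} The pair $(B_1,A)$ has a smooth density, see \cite{Dr} and the general results of \cite{CHLT}. For hypoelliptic equations driven by fBm, sharp local lower bounds on the density are proved in \cite{GOT}. \textit{(iii)} As for any element of the second chaos, the characteristic function of $A$ is a product over the eigenvalues of a Hilbert--Schmidt operator \cite{FU}. Analogues of (\ref{levy}) exist for some Gaussian processes with a finite-dimensional Markov structure \cite{IKM}. To our knowledge, however, the eigenvalues have not been determined for any $H\ne1/2$.

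\smallskip

The present article solves this eigenvalue problem for all $H\in(1/4,1)$, and thereby extends (\ref{levy}). Set
$$
\alpha=\frac12-H,\qquad c_H=\Gamma(2H+1)\sin(\pi H),\qquad \theta=\frac{\pi(2H-1)^2}{8H}.
$$
The function
\begin{equation}\label{w}
w(\xi)=\frac{\xi-|\xi|^{1-2H}}{\xi-1},\qquad w(1)=2H,
\end{equation}
is positive on $\R\setminus\{0\}$. For $x>0$ we put
\begin{equation}\label{rho}
\rho(x)=\frac{\cos(\pi H)}{\pi}\,\frac{(1-ix)\,x^{2H-1}}{1-2i\sin(\pi H)x^{2H}-x^{4H}}\,\exp\Big(\frac1{\pi i}\int_\R\frac{\log w(\xi)}{\xi-ix}\,d\xi\Big).
\end{equation}
For $T>0$ and $n\ge1$ let
\begin{equation}\label{Jn}
J_n(T)=\int_{(0,\infty)^n}\frac{\rho(x_1)\overline{\rho(x_2)}\rho(x_3)\cdots}{(x_1+i)(x_1+x_2)\cdots(x_{n-1}+x_n)}\,e^{-T(x_1+\cdots+x_n)}\,dx,
\end{equation}
where the numerator has $n$ factors and every second one is conjugated. Finally, define
$$
U(T)=1+\sum_{n\ge1}J_{2n}(T)-e^{i(T+\theta)}\sum_{n\ge0}\overline{J_{2n+1}(T)}
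$$
and the \emph{phase}
\begin{equation}\label{phase}
\varphi(T)=T+\theta-2\arg U(T),\qquad \Theta(\nu)=\varphi\big((c_H\nu)^{1/(2H)}\big).
\end{equation}

\begin{thm}\label{thm:law}
Let $H\in(1/4,1)$.
\begin{enumerate}
\item There are $C<\infty$ and $\kappa<1$ such that $|J_n(T)|\le C\kappa^n/(1+T)$ for all $n$ and $T$. The function $U$ is continuous and has no zeros. Choose in (\ref{phase}) the continuous argument which vanishes at infinity. Then $\Theta$ is a real analytic bijection of $(0,\infty)$ with $\Theta'>0$. We denote its inverse by $\omega$.

\item Define the entire functions
$$
\cC(\lambda)=\prod_{k\ge1}\Big(1+\frac{\lambda^2}{\omega((2k-1)\pi)^2}\Big),\qquad
\cS(\lambda)=\frac\lambda2\prod_{k\ge1}\Big(1+\frac{\lambda^2}{\omega(2k\pi)^2}\Big).
$$
Then, for $\lambda\in\R$ and $x\in\R^2$,
\begin{equation}\label{main}
\EX\big[e^{i\lambda A}\,\big|\,B_1=x\big]=\frac{\lambda}{2\cS(\lambda)}\exp\Big(-\frac{|x|^2}{2}\Big(\frac{\lambda\,\cC(\lambda)}{2\cS(\lambda)}-1\Big)\Big),
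\end{equation}
$$
\EX e^{i\lambda A}=\frac1{\cC(\lambda)},\qquad \EX e^{i\lambda X}=\frac1{\sqrt{\cC(\lambda)^2+\cS(\lambda)^2}}.
$$

\item For $\lambda>0$ we have $\cC=\frac12e^{\Lambda}(1+p)$ and $\cS=\frac12e^{\Lambda}(1-p)$, where
$$
\Lambda(\lambda)=\frac1\pi\int_0^\infty\frac{\lambda^2\,\Theta(\nu)}{\lambda^2+\nu^2}\,\frac{d\nu}\nu,\qquad
p(\lambda)=\frac2\pi\int_0^\infty\frac{\lambda\cos\Theta(\nu)}{\lambda^2+\nu^2}\,d\nu .
$$

\item Let $N_k,N_k'$ and $Z_k,Z_k'$ be independent standard normal variables in $\R$ and $\R^2$, respectively, and let $\beta_k=\omega'(2k\pi)^{1/2}$. Then
$$
X\stackrel{(d)}{=}\sum_{k\ge1}\frac{N_kN_k'}{\omega((k-\frac12)\pi)},
$$
and the law of $A$ given $B_1=x$ is that of
\begin{equation}\label{series}
\sum_{k\ge1}\frac{|Z_k+\beta_kx|^2-|Z_k'+\beta_kx|^2}{2\,\omega(2k\pi)}.
\end{equation}
\end{enumerate}
\end{thm}

For $H=1/2$ we have $\rho=0$, $\theta=0$ and $\Theta(\nu)=\nu$. Thus $\cC(\lambda)=\cosh(\lambda/2)$ and $\cS(\lambda)=\sinh(\lambda/2)$, and (\ref{main}) reduces to (\ref{levy}). The theorem also gives the joint law of the increment and of all double integrals of a $d$-dimensional fBm over an interval. Indeed, after a rotation, a linear combination of its areas is a combination of the areas of independent planar fBms.

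Two limitations should be stated. The phase is a convergent series of explicit integrals, and we do not claim an elementary closed form. Moreover, the result concerns one time interval. The dependence between the areas of several intervals is not addressed.

\smallskip

The series is well adapted to large arguments, and it leads to our second result.

\begin{thm}\label{thm:asy}
Let $H\in(1/4,1)$.
\begin{enumerate}
\item As $\tau\to\infty$,
$$
\big(c_H\,\omega(\tau)\big)^{1/(2H)}=\tau-\theta-\frac{2\alpha^2+2\alpha\sin\big(\frac{\pi}{4H}-\tau\big)}{\tau}+o(\tau^{-1}).
$$
\item Let $L=(c_H\lambda)^{1/(2H)}$ and $b_H=\frac{2H}\pi\int_0^\infty(\varphi(T)-T-\theta 1_{\{T>1\}})\frac{dT}{T}$. As $\lambda\to\infty$,
$$
\EX e^{i\lambda A}\sim\sqrt2\,\EX e^{i\lambda X}\sim 2e^{-b_H}L^{-\alpha^2}\exp\Big(-\frac{L}{2\sin(\pi/(4H))}\Big).
$$
\item The density $q_A$ of $A$ satisfies $\sup|q_A^{(j)}|\le C^{j+1}(j!)^{2H}$ for all $j$, and $|q_A^{(j)}(0)|\ge C^{-j-1}(j!)^{2H}$ for even $j$. In particular, it extends to an entire function if $H<1/2$, and it is not analytic at $0$ if $H>1/2$.
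\end{enumerate}
\end{thm}

The third result concerns the joint density $q(x,z)$ of $(B_1,A)$. This pair solves the simplest hypoelliptic equation driven by $B$. Let $D(x,z)$ be the associated control distance, that is, the smallest Cameron--Martin norm of a planar path which goes from $0$ to $x$ in unit time and has area $z$. We extend $\Theta$ to an odd function.

\begin{thm}\label{thm:dens}
Let $H\in(1/4,1)$. For all $x\in\R^2$ and $z\in\R$,
\begin{equation}\label{dist}
D(x,z)^2=\sup_{|u|<\omega(2\pi)}\Big\{2uz+|x|^2\,\frac u2\cot\frac{\Theta(u)}2\Big\},
\end{equation}
and, with a constant $C$ depending only on $H$,
$$
\frac1C\,\frac{e^{-D(x,z)^2/2}}{\sqrt{1+|x|D(x,z)}}\le q(x,z)\le C\,\frac{e^{-D(x,z)^2/2}}{\sqrt{1+|x|D(x,z)}}.
$$
\end{thm}

For $H=1/2$ this is the sharp heat kernel estimate on the Heisenberg group \cite{BGG,Li}. We know of no earlier global bounds of matching order for a non-Gaussian hypoelliptic equation with $H\ne1/2$.

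\smallskip

We now describe the method and its sources. The eigenfunctions of the area solve a nonlocal equation on an interval, with symbol $\xi-|\xi|^{1-2H}$. Dividing out the real zero of such a symbol, factorizing what remains and passing to integral equations with kernel $e^{-Tx}/(x+y)$ is a known route to eigenvalue asymptotics. It was used for fractional covariance operators by Chigansky and Kleptsyna \cite{CK} and by Nazarov \cite{Na}; see also Kwa\'snicki \cite{Kw} for the fractional Laplacian. In our problem the symbol is not even, and the law requires all eigenvalues, not only the small ones. The key observation is that the quotient $w$ is a Muckenhoupt weight. The eigenvalue condition then becomes a condition on the phase of the Krein function of $w$, a continuous analogue of an orthogonal polynomial \cite{De}. This function has an expansion in powers of a Hankel operator, of the kind used in \cite{GC,IK}, and the Muckenhoupt property makes it converge for every $T$. Since the Krein function has no zeros in the upper half-plane, the eigenvalues are also labelled exactly.

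\smallskip

Section \ref{sec:prelim} introduces the area operator and collects the analytic tools. Theorem \ref{thm:law} is proved in Section \ref{sec:phase}, Theorem \ref{thm:asy} in Section \ref{sec:asy} and Theorem \ref{thm:dens} in Section \ref{sec:dens}.

\section{Definition of the area operator and preliminaries}\label{sec:prelim}

From now on $a=2H\in(1/2,2)$, so that $2\alpha=1-a$. Fourier transforms are normalized by $\hat f(\xi)=\int f(t)e^{it\xi}dt$, and functions on an interval are extended by zero. Constants depend only on $H$ unless stated otherwise. We write $x\asymp y$ if $x/y$ lies between two positive constants.

\subsection{Definition of the area operator}
Let $\cH$ be the completion of the complex step functions on $[0,1]$ for the product
$$
\langle f,g\rangle=\frac{c_H}{2\pi}\int_\R\hat f(\xi)\overline{\hat g(\xi)}\,|\xi|^{1-a}d\xi .
$$
Then $\langle 1_{[0,s]},1_{[0,t]}\rangle$ is the covariance of fBm, and each $B^{(j)}$ extends to an isonormal process $f\mapsto B^{(j)}(f)$ on the real part of $\cH$. The element $\one=1_{[0,1]}$ has norm one. Since $|\alpha|<1/2$, the space $\cH$ consists of the elements of the Sobolev space $W^{\alpha,2}(\R)$ supported in $[0,1]$, and $C_c^\infty(0,1)$ is dense in it. Recall also that extension by zero maps $W^{\sigma,2}(0,1)$ into $W^{\sigma,2}(\R)$ for $0\le\sigma<1/2$, see \cite[Chapter 1]{LM}.

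Let $\cK$ be the Fourier multiplier with symbol $|\xi|^{1-a}$. It maps compactly supported elements of $W^{\sigma,2}$ into $W^{\sigma-2\alpha,2}_{\rm loc}$. The Cameron--Martin path of $f\in\cH$ is
$$
h_f(t)=\langle f,1_{[0,t]}\rangle,\qquad t\in[0,1].
$$
It satisfies $h_f'=c_H\cK f$ on $(0,1)$. Hence $h_f$ belongs to $W^{1-\alpha,2}(0,1)$ and is continuous, and
$$
Mf=h_f-\tfrac12h_f(1)\one
$$
defines a bounded operator on $\cH$ which preserves real elements. For $\lambda$ such that $1+\lambda M$ is invertible we set
$$
m(\lambda)=\frac\lambda2\big\langle(1+\lambda M)^{-1}\one,\one\big\rangle .
$$

\begin{lem}\label{lem:M}
The operator $M$ is skew-adjoint, injective and Hilbert--Schmidt. For real $f,g$, the area of the path $(h_f,h_g)$ is $\langle Mf,g\rangle$. For real $\lambda\neq0$ and $\eta\in\R^2$,
\begin{equation}\label{gauss}
\EX e^{i\lambda A+i\eta\cdot B_1}=\det(1-\lambda^2M^2)^{-1/2}\exp\big(-|\eta|^2m(\lambda)/\lambda\big).
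\end{equation}
\end{lem}

\begin{proof}
For real $f,g\in C_c^\infty(0,1)$ the paths $h_f,h_g$ are smooth, and
$$
\langle Mf,g\rangle=\int_0^1h_f\,dh_g-\frac12h_f(1)h_g(1)=\frac12\int_0^1(h_f\,dh_g-h_g\,dh_f).
$$
By density, $M$ is skew-adjoint and represents the area. If $Mf=0$, then $h_f$ is constant, hence zero, and so $f=0$.

The Riemann sums of $A$ lie in the span of the products $B^{(1)}(f)B^{(2)}(g)$. Their covariances with such a product are the Riemann sums of the area of $(h_f,h_g)$. Therefore $M$ is Hilbert--Schmidt and, for a real orthonormal basis $(f_j)$,
$$
A=\sum_{j,l}\langle Mf_j,f_l\rangle B^{(1)}(f_j)B^{(2)}(f_l).
$$
Put $Y=\sum_jB^{(1)}(f_j)Mf_j\in\cH$. Integrating out $B^{(2)}$, the left side of (\ref{gauss}) becomes $\EX\exp(i\eta_1B^{(1)}(\one)-\frac12\|\lambda Y+\eta_2\one\|^2)$. With $R=(1-\lambda^2M^2)^{-1}$, this Gaussian integral equals
$$
\det(1-\lambda^2M^2)^{-1/2}\exp\Big(-\frac{\eta_2^2}2-\frac{\eta_1^2}2\langle R\one,\one\rangle+\frac{\lambda^2\eta_2^2}2\langle RM\one,M\one\rangle\Big).
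$$
There is no mixed term because $\langle RM\one,\one\rangle=0$. The same identity gives $\langle R\one,\one\rangle=2m(\lambda)/\lambda$. Since $\lambda^2\langle RM\one,M\one\rangle=1-\langle R\one,\one\rangle$, formula (\ref{gauss}) follows.
\end{proof}

\subsection{Analytic preliminaries}
Let $\HH^2_\pm$ be the Hardy spaces of the upper and lower half-planes, that is, the Fourier transforms of $L^2(\R_\pm)$. Let $P_\pm$ be the orthogonal projections of $L^2(\R)$ onto them. A product of two elements of $\HH^2_\pm$ is integrable, and its inverse Fourier transform is bounded and supported in $\R_\pm$. We write $g^*(z)=\overline{g(\bar z)}$ and $e_T(\xi)=e^{iT\xi}$.

We shall use that the Laplace transform is bounded on $L^2(0,\infty)$ and that its square, the operator with kernel $1/(x+y)$, has norm $\pi$. In particular,
\begin{equation}\label{FRiesz}
\int_0^\infty|g(ix)|^2dx\le C\|g\|_2^2,\qquad g\in\HH^2_+ .
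\end{equation}

By (\ref{w}), we have $w(\xi)\asymp|\xi/(\xi+i)|^{1-a}$ on $\R$, and $w-1=O(|\xi|^{-\min(a,1)})$ at infinity. Since $a>1/2$ and $|1-a|<1$, the functions $\log w$ and $w^{\pm1/2}-1$ belong to $L^2(\R)$. Define the outer function
$$
\Phi(z)=\exp\Big(\frac1{2\pi i}\int_\R\frac{\log w(\xi)}{\xi-z}\,d\xi\Big),\qquad \im z>0,
$$
and let $\log\Phi$ denote the exponent. It is continuous up to $\R\setminus\{0\}$, where $\log w$ is smooth. There $|\Phi|^2=w$, and we put $r=\Phi/\overline\Phi=\Phi^2/w$.

\begin{lem}\label{lem:WH}
\begin{enumerate}
\item We have $\Phi-1\in\HH^2_+$, $\Phi^{-1}-1\in\HH^2_+$ and $r-1\in L^2(\R)$.
\item The restrictions of $r$ to $\R_\pm$ have bounded analytic extensions $r_\pm$ to the quadrants $\{\pm\re z>0,\ \im z>0\}$. These are continuous up to the boundary except at $0$, and
$$
r_+(ix)-r_-(ix)=-2\pi i\rho(x),\qquad|\rho(x)|\le C(1+x)^{-a},\qquad x>0 .
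$$
\item We have $2\im\log\Phi(1)=\theta$ and $\rho(0+)=\pi^{-1}\sin(\pi\alpha)e^{i\theta_0}$, where $\theta_0=\frac\pi{2a}-\frac\pi2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On $\R$, the function $\im\log\Phi$ is a multiple of the Hilbert transform of $\log w$, so it is square integrable. This gives $r-1\in L^2$, and also $\Phi^{\pm1}-1\in L^2$, because $|\Phi^{\pm1}-1|\le|w^{\pm1/2}-1|+|\im\log\Phi|$. As $\Phi^{\pm1}$ is outer, Smirnov's theorem yields $\Phi^{\pm1}-1\in\HH^2_+$.

\smallskip

(2) The restrictions of $w$ to $\R_\pm$ extend to the two quadrants as
$$
w_+(z)=z^{1-a}\,\frac{z^a-1}{z-1},\qquad w_-(z)=(-z)^{1-a}\,\frac{(-z)^a+1}{1-z}.
$$
Since $a<2$, they have no zeros in the closed quadrants away from $0$. Hence $|w_\pm(z)|\asymp|z/(z+i)|^{1-a}$ there. The function $2\log|\Phi|$ is the Poisson integral of $\log w$, so that $|\Phi(z)|^2\asymp|z/(z+i)|^{1-a}$ as well. Thus $r_\pm=\Phi^2/w_\pm$ is bounded. From $w_\pm(ix)=(ix-e^{\pm i\pi\alpha}x^{1-a})/(ix-1)$ we obtain
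$$
\frac1{w_+(ix)}-\frac1{w_-(ix)}=\frac{2i\sin(\pi\alpha)\,(ix-1)\,x^{a-1}}{1-2i\cos(\pi\alpha)x^a-x^{2a}}.
$$
Since $\sin(\pi\alpha)=\cos(\pi H)$ and $\cos(\pi\alpha)=\sin(\pi H)>0$, both claims on $\rho$ follow.

\smallskip

(3) Let $\ell(\eta)=\log\frac{1-\sgn(\eta)|\eta|^a}{1-\eta}$. Then
\begin{equation}\label{inv}
\log w(\eta)=(1-a)\log|\eta|+\ell(\eta),\qquad \log w(1/\eta)=\ell(\eta).
\end{equation}
Using $\int_0^1\log\frac{1+\eta}{1-\eta}\frac{d\eta}\eta=\frac{\pi^2}4$, we find
$$
I:=\int_{-1}^1\frac{\ell(\eta)}\eta\,d\eta=\frac{\pi^2}4\Big(1-\frac1a\Big).
$$
In the next integral, substitute $\xi=1/\eta$ on $\{|\xi|>1\}$ and use (\ref{inv}):
$$
\mathrm{p.v.}\int_\R\frac{\log w(\xi)}{\xi-1}\,d\xi=I-(1-a)\int_{-1}^1\frac{\log|\eta|}{1-\eta}\,d\eta=I+(1-a)\frac{\pi^2}4=-\pi\theta .
$$
This proves the first claim. For the second, note that $\ell$ is continuous with $\ell(0)=0$. By (\ref{inv}), as $x\downarrow0$ we have $2\log|\Phi(ix)|=(1-a)\log x+o(1)$ and
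$$
2\im\log\Phi(ix)=-\frac1\pi\int_\R\frac{\xi\log w(\xi)}{\xi^2+x^2}\,d\xi\longrightarrow-\frac{2I}\pi=\theta_0 .
$$
It remains to insert these limits in (\ref{rho}).
\end{proof}

For $T\ge0$, consider the Hankel operator $\cG_T:\HH^2_+\to\HH^2_-$ defined by $\cG_Tg=P_-(e_Trg)$.

\begin{lem}\label{lem:Hankel}
There is $\kappa\in(0,1)$ such that $\|\cG_T\|\le\kappa$ for all $T\ge0$. For $T>0$, $g\in\HH^2_+$ and $\im z<0$,
\begin{equation}\label{hankel}
(\cG_Tg)(z)=\int_0^\infty\frac{e^{-Tx}\rho(x)}{x+iz}\,g(ix)\,dx .
\end{equation}
Moreover, $P_-(e_T(r-1))$ is given by the same integral with $g=1$.
\end{lem}

\begin{proof}
Since $1/w\asymp\min(1,|\xi|)^{a-1}$ and $|a-1|<1$, the weight $1/w$ satisfies Muckenhoupt's condition $A_2$. By \cite{HMW}, $P_+$ is bounded on $L^2(1/w)$. Consequently there is $\kappa<1$ such that
$$
\Big|\int F_+\overline{F_-}\,\frac{d\xi}{w}\Big|\le\kappa\|F_+\|_{L^2(1/w)}\|F_-\|_{L^2(1/w)},\qquad F_\pm\in\HH^2_\pm\cap L^2(1/w).
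$$
Take bounded $g_\pm\in\HH^2_\pm$, and set $F_+=\Phi e_Tg_+$ and $F_-=\overline\Phi g_-$. These lie in $\HH^2_\pm$ by Lemma \ref{lem:WH}(1). The inequality becomes $|\int e_Trg_+\overline{g_-}|\le\kappa\|g_+\|_2\|g_-\|_2$, and the norm bound follows by density.

Next, we have $(P_-F)(z)=-\frac1{2\pi i}\int\frac{F(\xi)}{\xi-z}d\xi$ for $\im z<0$. If $g\in\HH^2_+$ is rational, we may rotate both half-lines onto $i\R_+$, and Lemma \ref{lem:WH}(2) gives (\ref{hankel}). Such functions are dense, and both sides are continuous in $g$ by (\ref{FRiesz}). For $e_T(r-1)$ the same rotation is justified by Jordan's lemma.
\end{proof}

\section{Computation of the phase}\label{sec:phase}

This section contains the proof of Theorem \ref{thm:law}. We first construct the Krein function of $w$ as a series, and then relate it to the operator $M$.

\subsection{The Krein function}
For $T\ge0$ define elements of $\HH^2_-$ by
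$$
\gamma_1=P_-(e_T(r-1)),\qquad\gamma_{n+1}=\cG_T\gamma_n^* .
$$
By Lemma \ref{lem:Hankel}, $\|\gamma_n\|_2\le\kappa^{n-1}\|r-1\|_2$. We may therefore set
\begin{equation}\label{Pi}
g_-=\sum_{n\ge1}\gamma_{2n},\qquad g_+=-\sum_{n\ge0}\gamma_{2n+1}^*,\qquad\Pi_T=\frac{1+g_-+e_Trg_+}{\Phi}.
\end{equation}

\begin{prop}\label{prop:Krein}
\begin{enumerate}
\item We have $\Pi_T=1+\hat u_T$ with $u_T\in L^2(0,T)$, and
\begin{equation}\label{orth}
\int_\R(w\Pi_T-1)\,\overline{\hat v}\,d\xi=0\qquad\text{for all }v\in L^2(0,T).
\end{equation}
The map $T\mapsto u_T$ is continuous from $[0,\infty)$ to $L^1(\R)$.
\item The entire function $\Pi_T$ has no zeros in $\{\im z\ge0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The recursion for $\gamma_n$ gives $g_-+\cG_Tg_+=0$ and $\gamma_1+\cG_Tg_-^*+g_+^*=0$. The first identity says that $\Phi\Pi_T-1\in\HH^2_+$. The second says that
$$
\overline{e_T}\,(\overline\Phi\Pi_T-1)=\overline{e_T}\,(\overline r-1)+\overline{e_Tr}\,g_-+g_+\in\HH^2_- .
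$$
By Lemma \ref{lem:WH}(1), it follows that
$$
\Pi_T-1\in\Phi^{-1}\HH^2_+\qquad\text{and}\qquad\overline{e_T}\,(\Pi_T-1)\in\overline\Phi{}^{-1}\HH^2_- .
$$
Since $\Phi^{-1}-1\in\HH^2_+$, the inverse Fourier transform $u_T$ of $\Pi_T-1$ lies in $L^2+L^\infty$. It is supported both in $[0,\infty)$ and in $(-\infty,T]$, so $u_T\in L^2(0,T)$.

Each $\gamma_n$ is continuous in $T$ with values in $L^2$, and the series in (\ref{Pi}) converge uniformly. Hence $\Phi(\Pi_T-1)$ is continuous in $L^2$, so $u_T$ is continuous in $L^2+L^\infty$, and thus in $L^1$.

Finally,
$$
w\Pi_T-1=(\overline\Phi-1)+\overline\Phi g_-+e_T\Phi g_+ .
$$
The inverse Fourier transforms of the first two terms are supported in $(-\infty,0]$, and that of the third in $[T,\infty)$. This proves (\ref{orth}) for $v\in C_c^\infty(0,T)$. The general case follows by density, because $w\Pi_T-1\in L^2(1/w)$ and $\|\hat v\|_{L^2(w)}\le C_T\|v\|_2$.

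\smallskip

(2) Suppose that $\Pi_T(z_0)=0$ with $\im z_0\ge0$. On $[0,T]$, define
$$
f(t)=e^{-iz_0t}\Big(1+\int_0^te^{iz_0y}u_T(y)\,dy\Big).
$$
Then $f'+iz_0f=u_T$, $f(0)=1$ and $f(T)=0$, so that $\Pi_T(\xi)=-i(\xi-z_0)\hat f(\xi)$. By the Dirichlet--Jordan theorem, $\int_{-R}^R\hat f\,d\xi\to\pi$ as $R\to\infty$. Taking $v=f$ in (\ref{orth}) and keeping real parts, we get
$$
0=-\im z_0\int_\R w|\hat f|^2d\xi-\pi,
$$
which is impossible.
\end{proof}

As $\Pi_T(z)\to1$ at infinity in the closed upper half-plane, it has there a unique continuous logarithm which vanishes at infinity. By Proposition \ref{prop:Krein}, $\log\Pi_T(1)$ is continuous in $T$, and it vanishes for $T=0$.

\begin{lem}\label{lem:U}
We have $|J_n(T)|\le C\kappa^n/(1+T)$, $U(T)=\Phi(1)\Pi_T(1)$ and
\begin{equation}\label{phiPi}
\varphi(T)=T-2\im\log\Pi_T(1).
\end{equation}
In particular, $\varphi$ is continuous, $\varphi(0+)=0$ and $\varphi(T)=T+\theta+O(1/T)$.
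\end{lem}

\begin{proof}
By (\ref{hankel}), with the convention $\gamma_0=1$,
\begin{equation}\label{rec}
\gamma_{n+1}(z)=\int_0^\infty\frac{e^{-Tx}\rho(x)}{x+iz}\,\overline{\gamma_n(-ix)}\,dx .
\end{equation}
This extends $\gamma_n$ analytically to the complement of $i[0,\infty)$. Iterating gives $\gamma_n(1)=J_n(T)$. The multiple integral converges absolutely, since $\rho$ is bounded and the kernel $1/(x+y)$ is bounded on $L^2(0,\infty)$.

As $a>1/2$, Lemma \ref{lem:WH}(2) yields $\|e^{-Tx}\rho\|_2\le C(1+T)^{-1/2}$. By (\ref{rec}), $\gamma_1(-\xi)$ is the Fourier transform of the Laplace transform of $e^{-Tx}\rho$. Hence $\|\gamma_n\|_2\le C\kappa^n(1+T)^{-1/2}$. Now use $|x+iz|\ge\re z$, the Cauchy--Schwarz inequality and (\ref{FRiesz}) in (\ref{rec}). For $\re z>0$ we obtain
\begin{equation}\label{gbound}
|\gamma_1(z)|\le\frac{C}{T\re z},\qquad|\gamma_n(z)|\le\frac{C\kappa^n}{(1+T)\re z},\quad n\ge2 .
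\end{equation}
Together with $\int|\rho(x)|\,|x+i|^{-1}dx<\infty$, this proves the bound on $J_n$.

By (\ref{gbound}), the series for $g_\pm$ converge locally uniformly in the right half-plane. So the identity
$$
\Phi(z)\Pi_T(z)=1+g_-(z)+e^{iTz}r_+(z)g_+(z)
$$
holds at every point of $(0,\infty)$, and by analytic continuation in the first quadrant. At $z=1$ the right side equals $U(T)$, because $r(1)=e^{i\theta}$. On the ray $1+i[0,\infty)$ it equals $1+O(1/T)$, uniformly. Now $\log\Phi+\log\Pi_T$ is a continuous logarithm of this function on the ray, and it vanishes at infinity. Hence $\log\Phi(1)+\log\Pi_T(1)=O(1/T)$. Its imaginary part is therefore the branch of $\arg U(T)$ chosen in (\ref{phase}), and (\ref{phiPi}) follows from Lemma \ref{lem:WH}(3).
\end{proof}

\subsection{The boundary value problem}
The next statement explains why $\Theta$ governs the spectrum of $M$.

\begin{prop}\label{prop:bvp}
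Let $\nu>0$, and let $f\in\cH$ be such that $f+i\nu Mf$ is a multiple of $\one$. Then $f$ is continuous on $[0,1]$ and
$$
f(1)=e^{-i\Theta(\nu)}f(0).
$$
If $f(0)=0$, then $f=0$.
\end{prop}

\begin{proof}
By assumption, $f+i\nu h_f$ is constant on $[0,1]$. Thus $f\in W^{1-\alpha,2}(0,1)$, and its extension by zero lies in $W^{\sigma,2}(\R)$ for all $\sigma<1/2$. Since $2\alpha<1/2$, we get $\cK f\in L^2_{\rm loc}$. Hence $f\in W^{1,2}(0,1)$ and $f'=-i\nu c_H\cK f$ on $(0,1)$.

Let $T=(c_H\nu)^{1/a}$ and $f_T(t)=f(t/T)$. Then $f_T'+i\cK f_T=0$ on $(0,T)$. Integration by parts gives
$$
F(\xi):=-i(\xi-1)\hat f_T(\xi)=f(0)-f(1)e^{iT\xi}+\hat u(\xi),\qquad u=f_T'+if_T\in L^2(0,T).
$$
By (\ref{w}), $wF=-i(\xi-|\xi|^{1-a})\hat f_T$. The equation for $f_T$ therefore reads
\begin{equation}\label{orth2}
\int_\R wF\,\overline{\hat v}\,d\xi=0\qquad\text{for all }v\in C_c^\infty(0,T).
\end{equation}
For such $v$ we have $\int\hat v\,d\xi=0$, so $\Pi_T$ also satisfies (\ref{orth2}), by (\ref{orth}). The same holds for $e_T\overline{\Pi_T}$, as one sees by conjugating and replacing $v$ by $\overline{v(T-\cdot)}$. Consequently
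$$
F-f(0)\Pi_T+f(1)e_T\overline{\Pi_T}
$$
satisfies (\ref{orth2}), and it is the Fourier transform of an element of $L^2(0,T)$. By density, it is orthogonal to itself in $L^2(w)$. Thus
$$
F=f(0)\Pi_T-f(1)e_T\overline{\Pi_T}.
$$
Evaluate this at $\xi=1$, where $F$ vanishes and $\Pi_T$ does not. By (\ref{phiPi}), we obtain $f(1)=e^{-i\varphi(T)}f(0)$. If $f(0)=0$, then $f(1)=0$ and $F=0$, so $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}
We proceed in four steps.

\smallskip

\noindent{\bf (1) The spectrum of $M$.}
By Lemma \ref{lem:M}, $\cH$ has an orthonormal basis of eigenvectors of $M$. The eigenvalues are nonzero and come in pairs $\pm i\mu_k$, with conjugate eigenvectors. If $Mf=i\mu f$ with $\mu>0$, then Proposition \ref{prop:bvp} applies with $\nu=1/\mu$. Here $f(0)=\frac{i\nu}2\langle f,\one\rangle$. So an eigenvector is never orthogonal to $\one$, and every eigenvalue is simple. Writing $\mu_1>\mu_2>\cdots>0$, we get
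\begin{equation}\label{weyl}
m(\lambda)=\sum_{k\ge1}\frac{\varpi_k\lambda}{1+\lambda^2\mu_k^2},\qquad\varpi_k>0,\quad\sum_{k\geq 1}\varpi_k=\frac12 .
\end{equation}
In particular, $\re m(\lambda)>0$ for $\re\lambda>0$.

Now let $\nu>0$ differ from all $1/\mu_k$, and put $f=(1+i\nu M)^{-1}\one$. Then $f=1+m(i\nu)-i\nu h_f$ on $[0,1]$, and $i\nu h_f(1)=2m(i\nu)$. Hence $f(0)=1+m(i\nu)$ and $f(1)=1-m(i\nu)$. Proposition \ref{prop:bvp} gives
\begin{equation}\label{tan}
\frac{1-m(i\nu)}{1+m(i\nu)}=e^{-i\Theta(\nu)},\qquad\text{that is,}\qquad\tan\frac{\Theta(\nu)}2=\sum_{k\ge1}\frac{\varpi_k\nu}{1-\nu^2\mu_k^2}.
\end{equation}
The last sum has a positive derivative between its poles, and these poles are simple. Since $\Theta$ is continuous and $\Theta(0+)=0$, it follows that $\Theta$ is real analytic, that $\Theta'>0$, and that $\Theta(1/\mu_k)=(2k-1)\pi$. With Lemma \ref{lem:U} and Proposition \ref{prop:Krein}(2), this proves assertion (1). It also shows that
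$$
\mu_k=\frac1{\omega((2k-1)\pi)},\qquad\det(1-\lambda^2M^2)=\cC(\lambda)^2 .
$$

\smallskip

\noindent{\bf (2) The characteristic functions.}
By (\ref{weyl}), the function $\cC m$ is entire and odd, its derivative at $0$ is $1/2$, and $|\cC(\lambda)m(\lambda)|\le\frac12|\lambda|\,\cC(|\lambda|)$. By Lemma \ref{lem:U}, $\mu_k\asymp k^{-a}$. Hence $\cC$ has order $1/a<2$, and $\cC m$ has order at most $1/a$. The nonzero zeros of $\cC m$ are those of $m$. They lie on the imaginary axis, and by (\ref{tan}) they are simple and located at $\pm i\omega(2k\pi)$. Hadamard's theorem, applied in the variable $\lambda^2$, gives
\begin{equation}\label{SCm}
\cS=\cC m .
\end{equation}
Taking $\eta=0$ in (\ref{gauss}) yields $\EX e^{i\lambda A}=1/\cC(\lambda)$. Fourier inversion in $\eta$ yields (\ref{main}). Finally, since $X=A+\frac12B^{(1)}_1B^{(2)}_1$,
$$
\EX e^{i\lambda X}=\frac{\lambda}{2\cS}\int_{\R^2}\exp\Big(-\frac{\lambda\cC}{4\cS}|x|^2+\frac{i\lambda}2x_1x_2\Big)\frac{dx}{2\pi}=(\cC^2+\cS^2)^{-1/2}.
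$$

\smallskip

\noindent{\bf (3) The integral representation.}
Let $n(\nu)=\#\{k:1/\mu_k<\nu\}$. Then, for $\lambda>0$,
$$
\log\cC(\lambda)=\int_0^\infty\frac{2\lambda^2\,n(\nu)}{\lambda^2+\nu^2}\,\frac{d\nu}\nu .
$$
The function $\log(1+m)$ is analytic in the right half-plane, and its imaginary part is bounded by $\pi/2$. By (\ref{tan}), the boundary value of this imaginary part at $\pm i\nu$ is $\pm(\Theta(\nu)/2-\pi n(\nu))$. The Schwarz integral formula and $m(0)=0$ give
$$
\log(1+m(\lambda))=\frac2\pi\int_0^\infty\frac{\lambda^2}{\lambda^2+\nu^2}\Big(\frac{\Theta(\nu)}2-\pi n(\nu)\Big)\frac{d\nu}\nu .
$$
Adding the two identities, we find $\cC+\cS=e^\Lambda$. Next, $(1-m)/(1+m)$ is bounded and analytic in the right half-plane, with boundary values $e^{\mp i\Theta(\nu)}$ at $\pm i\nu$. By Poisson's formula it equals $p(\lambda)$ for $\lambda>0$. Thus $\cC-\cS=pe^\Lambda$, which proves assertion (3).

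\smallskip

\noindent{\bf (4) The series.}
Let $\sigma_k$ be the singular values of $M+\frac12\langle\cdot,\one\rangle\one$. Then $X$ has the law of $\sum\sigma_kN_kN_k'$, so that $\prod(1+\lambda^2\sigma_k^2)=\cC^2+\cS^2$. The functions $\cC$ and $\cS$ have no common zero. By (\ref{tan}) and (\ref{SCm}), the zeros of $\cC^2+\cS^2$ on the positive imaginary axis are therefore the points $i\nu$ with $\tan^2(\Theta(\nu)/2)=1$, and they are simple. Hence $1/\sigma_k=\omega((k-\frac12)\pi)$.

For (\ref{series}), write $u_k=\omega(2k\pi)$, and let $M_0$ be the compression of $M$ to $\one^\perp$. It is injective: if $Mf$ is a multiple of $\one$, then $h_f$ is constant. If $f\perp\one$ and $(1+i\nu M_0)f=0$ with $\nu>0$, then Proposition \ref{prop:bvp} applies, and $f(1)-f(0)=-i\nu h_f(1)=0$. So either $f=0$ or $\nu$ is one of the $u_k$. Thus all eigenvalues of $M_0$ are of the form $\pm i/u_k$. Since $M\one\perp\one$, the Schur complement formula gives
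\begin{equation}\label{schur}
\frac{\lambda}{2m(\lambda)}=1+\lambda^2\big\langle(1+\lambda M_0)^{-1}M\one,M\one\big\rangle=1+\sum_{k\ge1}\frac{2\beta_k^2\lambda^2}{u_k^2+\lambda^2},
\end{equation}
for some $\beta_k\ge0$ with $\sum\beta_k^2/u_k^2<\infty$. At $\lambda=i\nu$ the left side equals $\frac\nu2\cot\frac{\Theta(\nu)}2$. Comparing residues at $\nu=u_k$ gives $\beta_k^2=1/\Theta'(u_k)=\omega'(2k\pi)>0$. In particular, all the numbers $\pm i/u_k$ are eigenvalues of $M_0$.

The $k$-th term of (\ref{series}) has characteristic function
$$
\Big(1+\frac{\lambda^2}{u_k^2}\Big)^{-1}\exp\Big(-\frac{\beta_k^2|x|^2\lambda^2}{u_k^2+\lambda^2}\Big).
$$
The terms are independent and centered, with summable variances. By (\ref{SCm}) and (\ref{schur}), the product of their characteristic functions is (\ref{main}). This completes the proof of Theorem \ref{thm:law}. \qed

\section{Asymptotic behavior of the phase}\label{sec:asy}

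For large $T$, all the integrals $J_n(T)$ are of the same order $1/T$. Their limits thus have to be summed.

\subsection{A summation formula}
Set
$$
j_n=\int_{(0,\infty)^n}\frac{e^{-(y_1+\cdots+y_n)}}{(y_1+y_2)\cdots(y_{n-1}+y_n)}\,dy,\qquad j_1=1 .
$$

\begin{lem}\label{lem:bessel}
For $|s|<1/2$ we have $\sum_{n\ge1}\big(\frac{\sin(\pi s)}\pi\big)^nj_n=s+s^2$.
\end{lem}

\begin{proof}
Let $K_\mu$ and $I_\mu$ be the modified Bessel functions of order $\mu=s+1/2$. The function $g(y)=\sqrt{y/\pi}\,e^{y/2}K_\mu(y/2)$ is analytic off $(-\infty,0]$. It is $O(|y|^{-s})$ at $0$, and at infinity $g(y)=1+(s+s^2)/y+O(|y|^{-2})$, uniformly up to the cut. The connection formula $K_\mu(xe^{i\pi})=e^{-i\pi\mu}K_\mu(x)-i\pi I_\mu(x)$ gives $\im g(-x+i0)=-\sin(\pi s)e^{-x}g(x)$ for $x>0$. By Cauchy's formula,
$$
g(y)=1+\frac{\sin(\pi s)}\pi\int_0^\infty\frac{e^{-x}g(x)}{x+y}\,dx .
$$
Letting $y\to\infty$, we find $s+s^2=\frac{\sin(\pi s)}\pi\int_0^\infty e^{-x}g(x)\,dx$. On the other hand, $e^{-y/2}g$ lies in $L^2(0,\infty)$, and the kernel $e^{-(x+y)/2}/(x+y)$ has norm at most $\pi$ on this space. So $e^{-y/2}g$ is given by the Neumann series of the above equation. Inserting this series in the last integral proves the claim.
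\end{proof}

\subsection{Proof of Theorem \ref{thm:asy}}

\noindent{\bf (1)} Substitute $x=y/T$ in (\ref{Jn}). By Lemma \ref{lem:WH}(3) and dominated convergence,
$$
\lim_{T\to\infty}TJ_n(T)=-i\Big(\frac{\sin(\pi\alpha)}\pi\Big)^nj_n\times
\begin{cases}e^{i\theta_0}&\text{for odd }n,\\ 1&\text{for even }n.\end{cases}
$$
The bound of Lemma \ref{lem:U} allows us to sum these limits. Applying Lemma \ref{lem:bessel} with $s=\pm\alpha$ separates the even and the odd terms, and we get
$$
U(T)=1-\frac{i}{T}\Big(\alpha^2+\alpha\,e^{i(T+\theta-\theta_0)}\Big)+o(T^{-1}).
$$
Since $\cos(\tau-\theta_0)=\sin(\frac\pi{4H}-\tau)$, this means that
$$
\varphi(T)=T+\theta+\frac{2\alpha^2+2\alpha\sin\big(\frac\pi{4H}-T-\theta\big)}{T}+o(T^{-1}).
$$
Inverting this relation gives the first assertion.

\smallskip

\noindent{\bf (2)} In the variable $T=(c_H\nu)^{1/a}$,
$$
\Lambda(\lambda)=\frac a\pi\int_0^\infty\frac{\varphi(T)}{1+(T/L)^{2a}}\,\frac{dT}T .
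$$
Split $\varphi(T)$ into $T$, $\theta1_{\{T>1\}}$ and a remainder. The first part contributes $L/(2\sin(\pi/(2a)))$. The second contributes $\frac\theta{2\pi}\log(1+L^{2a})=\alpha^2\log L+o(1)$. The remainder is $O(1/T)$ at infinity. It is $O(T^a+T)$ at zero, because $\Theta(\nu)=O(\nu)$ there by (\ref{tan}). So it contributes $b_H+o(1)$, by dominated convergence. Next,
$$
p(\lambda)=\frac{2a}\pi\int_0^\infty\frac{y^{a-1}}{1+y^{2a}}\cos\varphi(Ly)\,dy .
$$
Replacing $\varphi(Ly)$ by $Ly+\theta$ changes this integral by $o(1)$, so $p(\lambda)\to0$ by the Riemann--Lebesgue lemma. Hence $\cC\sim\cS\sim e^\Lambda/2$, and Theorem \ref{thm:law} gives the claim.

\smallskip

\noindent{\bf (3)} Since $1/\cC$ is positive and even,
$$
\sup|q_A^{(j)}|\le\frac1{2\pi}\int_\R\frac{|\lambda|^j}{\cC(\lambda)}\,d\lambda,
$$
and for even $j$ the right side equals $|q_A^{(j)}(0)|$. By (2), $1/\cC(\lambda)$ lies between two functions of the form $c\exp(-c'|\lambda|^{1/a})$. Thus the integral equals $\Gamma(a(j+1))$ up to a factor between $C^{-j-1}$ and $C^{j+1}$. Stirling's formula concludes the proof. \qed

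\section{Two-sided bounds for the joint density}\label{sec:dens}

We keep the notation $u_k=\omega(2k\pi)$. By (\ref{schur}), for $|u|<u_1$,
\begin{equation}\label{psi}
\psi(u):=\frac u2\cot\frac{\Theta(u)}2=1-\sum_{k\ge1}\frac{2\beta_k^2u^2}{u_k^2-u^2}.
\end{equation}
This function is even and concave, and it tends to $-\infty$ at $\pm u_1$. The proof of Theorem \ref{thm:dens} relies on the facts that $u_1<u_2$ and $\beta_1>0$.

\subsection{The control distance}
Encode a Cameron--Martin path $(h_f,h_g)$ by $F=f+ig\in\cH$. Its norm is $\|F\|$, its endpoint is $\langle F,\one\rangle$, and its area is $\frac12\langle iMF,F\rangle$ by Lemma \ref{lem:M}.

Let $|u|<u_1=1/\|M_0\|$. The form $\langle(1-iuM)F,F\rangle$ is coercive on $\one^\perp$. Among the paths with endpoint $x$, it therefore has a unique minimizer $F_u$, which depends smoothly on $u$. By the Schur complement formula (\ref{schur}), the minimum is $|x|^2\psi(u)$. So every path with endpoint $x$ and area $z$ satisfies $\|F\|^2\ge2uz+|x|^2\psi(u)$. This is one inequality in (\ref{dist}).

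Differentiating the minimum in $u$ shows that $F_u$ has area $-\frac12|x|^2\psi'(u)$. If $x\ne0$, the supremum in (\ref{dist}) is attained at an interior point $u$. There $F_u$ has area $z$ and $\|F_u\|^2=2uz+|x|^2\psi(u)$, which gives equality. If $x=0$, the supremum equals $2u_1|z|$, and this value is attained by an eigenvector of $M_0$ for one of the eigenvalues $\pm i/u_1$. Thus (\ref{dist}) is proved.

Choosing $u=0$ and $u=\pm u_1/2$ in (\ref{dist}), and using $\psi\le1$ for the upper bound, we also get
\begin{equation}\label{Dsize}
D(x,z)^2\asymp|x|^2+|z| .
\end{equation}

\subsection{End of the proof of Theorem \ref{thm:dens}}
The function (\ref{main}) is dominated by the integrable function $\lambda/(2\cS(\lambda))$, so $q$ is continuous. By symmetry we may assume that $z\ge0$.

For $y\in\R^2$, the density of $|Z_k+y|^2$ at $t>0$ is proportional to $e^{-t/2}I_0(|y|\sqrt t)$. It is log-concave, because $I_0(\sqrt t)$ is a product of factors $1+ct$ with $c>0$. Log-concavity is preserved by affine maps, convolutions and weak limits. By (\ref{series}), the conditional density of $A$ given $B_1=x$ is therefore log-concave. Its cumulant generating function on $(-u_1,u_1)$ is
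$$
\Psi(u)=\Psi_0(u)+\frac{|x|^2}2(1-\psi(u)),\qquad\Psi_0(u)=-\sum_{k\ge1}\log\Big(1-\frac{u^2}{u_k^2}\Big).
$$
For $u\in[0,u_1)$ put $\ep=u_1-u$. Separating the term $k=1$ here and in (\ref{psi}), we obtain
\begin{equation}\label{est}
e^{\Psi_0}\asymp\frac1\ep,\quad\Psi_0'\asymp\frac u\ep,\quad\Psi_0''\asymp\frac1{\ep^2},\quad-\psi'\asymp\frac u{\ep^2},\quad-\psi''\asymp\frac1{\ep^3}.
\end{equation}

Choose $u\in[0,u_1)$ with $\Psi'(u)=z$, and set $\delta=|x|^2/\ep$. The conditional density tilted by $e^{uA}$ is log-concave, with mean $z$ and variance $\Psi''(u)\asymp\ep^{-2}(1+\delta)$. The value of a log-concave density at its mean lies between $1/8$ and $1$ times the inverse of its standard deviation \cite[Lemma 5.5]{LV}. Hence, with $E(v)=vz+\frac12|x|^2\psi(v)$,
$$
q(x,z)\asymp\frac{e^{-|x|^2/2+\Psi(u)-uz}}{\sqrt{\Psi''(u)}}\asymp\frac{e^{-E(u)}}{\sqrt{1+\delta}}.
$$
The function $E$ is concave, its supremum is $D^2/2$ by (\ref{dist}), and $E'(u)=\Psi_0'(u)\ge0$. Therefore
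$$
0\le\tfrac12D(x,z)^2-E(u)\le\ep\,\Psi_0'(u)\le C .
$$
Finally, (\ref{est}) gives $z\asymp u\ep^{-1}(1+\delta)$. Since $\ep^2+u\asymp1$, relation (\ref{Dsize}) yields
$$
|x|^2D(x,z)^2\asymp\ep^2\delta^2+u\delta(1+\delta)\asymp\delta^2+u\delta .
$$
Thus $1+|x|D(x,z)\asymp1+\delta$, which completes the proof. \qed

\end{document}
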